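# Random Words, Common Subsequences and the Gaussian Unitary Ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two independent random words are drawn from a fixed alphabet of $k\ge2$ letters with arbitrary letter probabilities, one word being nearly $k$ times as long as the other. We show that the length of their longest common subsequence is governed by the Gaussian unitary ensemble. In the critical window its limiting distribution is a finite GUE integral. In a polynomial range beyond that window it has Tracy–Widom fluctuations about an explicit random centering. We also find the exact quadratic behavior of the Chvátal–Sankoff curve at its edge.

## 1 Introduction

The comparison of two strings is a basic task in molecular biology and computer science, and the simplest measure of their similarity is the length of a longest common subsequence. To interpret this length one needs its distribution for unrelated strings.

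Fix an alphabet $\{1,\dots,k\}$, $k\ge2$, and positive probabilities $p=(p_1,\dots,p_k)$. Let $X=X_1X_2\cdots$ and $Y=Y_1Y_2\cdots$ have independent letters with law $p$. The model is *homogeneous* if every $p_a=1/k$. Our object of study is
$$L(M,N)=\text{the length of a longest common subsequence of }X_1\cdots X_M\text{ and }Y_1\cdots Y_N .$$

Finding the next letter of $Y$ in $X$ takes $\sum_a p_a\cdot p_a^{-1}=k$ letters on average. So $L(M,N)=N$ with high probability if $M/N$ stays above $k$. We determine what happens as $M$ drops below $kN$. The answers involve the constants
$$S=\sum_a\frac1{p_a},\qquad \sigma^2=\frac{k-1}{k+1}\,S,\qquad \tau^2=\frac{k+3}{k+1}\,S-k(k+1),\qquad \theta=\frac{\tau^2}{\sigma^2}.$$
Since $S\ge k^2$, they are all positive. In the homogeneous model $\theta=1/k$.

There are three results. Let $\lambda_m$ be the largest eigenvalue of the $m\times m$ Gaussian unitary ensemble (GUE), with eigenvalue density proportional to $\Delta(\xi)^2e^{-\sum\xi_i^2/2}$, where $\Delta$ is the Vandermonde determinant. Let $Z$ be an independent standard normal variable.

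**Theorem 1.** *Suppose $N\to\infty$ and $(kN-M)/\sqrt N\to s\in\mathbb R$. Then for each $m\ge1$,*
$$\operatorname{Prob}\big(L(M,N)\le N-m\big)\longrightarrow\operatorname{Prob}(\sigma\lambda_m+\tau Z\le s).$$
*The limit equals*
$$\frac{(2\pi)^{-m/2}}{1!\,2!\cdots m!\,\sqrt{1+m\theta}}\int_{(-\infty,\,s/\sigma]^m}\Delta(\xi)^2\exp\Big(-\tfrac12\Big[\sum\xi_i^2-\frac{\theta}{1+m\theta}\Big(\sum\xi_i\Big)^2\Big]\Big)\,d\xi. \tag{1.1}$$

Its, Tracy and Widom [15] found an integral of the same form for the longest weakly increasing subsequence of one inhomogeneous word. Their integrand becomes that of (1.1) when the largest letter probability is replaced by $-\theta$ and its multiplicity by $m$.

For large $m$ the Gaussian term hides the fluctuations of $\lambda_m$. This term can, however, be computed from the two words separately. Put
$$H_M=\sum_u p_{u_1}p_{u_2}\cdots p_{u_{|u|}},$$
where $u$ runs over the distinct nonempty words that are subsequences of $X_1\cdots X_M$, and set
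$$R=\sum_{j=1}^N\frac1{p_{Y_j}}-kH_M,\qquad \mu=\frac{R^2}{4\sigma^2N}.$$
Let $F_2$ be the GUE Tracy–Widom distribution function [24].

**Theorem 2.** *Suppose $(kN-M)/\sqrt N\to\infty$ and $kN-M\le N^{13/25}$. Then for every real $x$,*
$$\operatorname{Prob}\Big(\frac{L(M,N)-N+\mu}{\mu^{1/3}}\le x\Big)\longrightarrow F_2(x).$$
*The conditional probability given $X$ converges in probability to the same limit.*

In the homogeneous model $\mu$ depends only on $X$. For fair binary words, $\mu=3(N-H_M)^2/(4N)$. Thus a typical fixed binary word, compared with a random one, gives the Tracy–Widom law.

The last result concerns lengths in a fixed ratio. By superadditivity the Chvátal–Sankoff curve
$$\gamma(\rho)=\lim_{N\to\infty}N^{-1}\,\mathrm E\,L(\lfloor\rho N\rfloor,N)$$
exists [7]. It equals $1$ for $\rho\ge k$.

**Theorem 3.** *As $\delta\downarrow0$,*
$$\gamma(k-\delta)=1-\frac{k+1}{4(k-1)S}\,\delta^2+o(\delta^2).$$

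For fair binary words this reads $\gamma(2-\delta)=1-\frac3{16}\delta^2+o(\delta^2)$.

All three theorems concern the edge $M\approx kN$. They do not address $M=N$, and we do not expect the exponent $13/25$ to be optimal.

Random matrix laws are well established for *increasing* subsequences of random words [25, 16, 15]; see [13] for Markovian words and [5] for subsequences that are both common and increasing. For unrestricted common subsequences, earlier work includes linear variance bounds for strongly biased letters [18], a central limit theorem under a variance hypothesis [12], and the asymptotics $\gamma(1)\sim2/\sqrt k$ for large homogeneous alphabets [17]. To our knowledge, no random matrix limit had been proved for $L$ over a fixed alphabet.

Much more is known about the Bernoulli matching model, in which the events $\{X_i=Y_j\}$ are replaced by independent events of probability $1/k$. Seppäläinen [23] found its limit curve, and its Tracy–Widom fluctuations were obtained in [20, 22]. Its edge was studied by Georgiou and Ortmann [9], who also bound the number of optimality regions for words near the edge. Majumdar [19] asked whether the Tracy–Widom law persists for actual words, and Theorem 2 answers this near the edge. The Bernoulli curve at $k-\delta$ is $1-\delta^2/(4k(k-1))+o(\delta^2)$. By Theorem 3, the dependence between matches multiplies this quadratic coefficient by exactly $(k+1)/k$ in the homogeneous model. In particular the two curves differ for every $k$.

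The proofs approximate $L$ by Brownian last passage percolation. For independent weights near an axis this strategy is due to Glynn and Whitt [10], Baik and Suidan [1], and Bodineau and Martin [3]; the analogue of Theorem 3 is Martin's [21]. Vető and Virág [26] obtain Brownian last passage percolation from a distance built on coalescing random walks. Bukh and Cox [6] study common subsequences through a particle system when one word is periodic.

The difficulty here is that all the walks move through the same word $X$ and are driven by the same word $Y$. We code $X$ by a uniformly distributed point of a simplex. This turns the walks into martingales with explicit covariances and separates off their common motion exactly.

## 2 Random Words

Throughout, $c$ and $C$ are positive constants that depend only on $p$ and may change from line to line.

### 2.1 Subsequences and particles

Let $\nu(i,a)=\min\{t>i:X_t=a\}$. For $m\ge1$ put
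$$T_m(j)=\min\{i\ge0:\ L(i,j)>j-m\}.$$
This is the length of the shortest prefix of $X$ that contains $Y_1\cdots Y_j$ as a subsequence after at most $m-1$ letters of the latter are deleted. Thus
$$L(M,N)\le N-m\iff T_m(N)>M. \tag{2.1}$$
The last letter is either kept or deleted, which gives a form of the threshold recursion of [14]:
$$T_m(j+1)=\min\big\{\nu(T_m(j),Y_{j+1}),\ T_{m-1}(j)\big\},\qquad T_m(0)=0,\quad T_0\equiv\infty. \tag{2.2}$$

We regard $T_m(j)$ as the position of particle $m$ at time $j$. A step is *free* if the first term attains the minimum. Since $L(\cdot,j)$ starts at $0$ and has increments $0$ or $1$, we have $T_m(j)\le T_{m-1}(j)$, with strict inequality when $j\ge m$. Hence
$$T_m(j)\le T_m(j+1)\le\nu(T_m(j),Y_{j+1}), \tag{2.3}$$
and the first inequality is strict when $j\ge m$.

### 2.2 Simplex representation

Let $\mathcal S$ be the simplex of probability row vectors on the alphabet, with vertices $e_a$ and the $\ell^1$ norm $|\cdot|$. Let $P_b$ be the identity matrix with row $b$ replaced by $p$, so that
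$$wP_b=w-w(b)e_b+w(b)p. \tag{2.4}$$
The image $\mathcal SP_b$ is the simplex with vertices $p$ and $e_a$, $a\ne b$. These $k$ simplices tile $\mathcal S$, and their relative volumes are $p_b$. Therefore, *if $w$ is uniform on $\mathcal S$ and $b$ is independent with law $p$, then $wP_b$ is uniform on $\mathcal S$.*

Each $P_b$ is stochastic and so does not increase distances. Every entry in the first column of $P_1P_2\cdots P_k$ is at least $p_1$, so this product contracts $\mathcal S$ by a factor $1-p_1$. Cutting a random product into groups of $k$ factors gives
$$\mathrm E\,\operatorname{diam}\big(\mathcal SP_{X_{i+r}}\cdots P_{X_{i+1}}\big)\le Ce^{-cr}. \tag{2.5}$$
These convex sets decrease with $r$. Almost surely they shrink to a point $w_i$, which is a function of $X_{i+1},X_{i+2},\dots$. Applying the products to an independent uniform point shows that $w_i$ is uniform on $\mathcal S$. In particular,
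$$w_{i-1}=w_iP_{X_i},\qquad \mathrm E\,w_i(a)=\frac1k,\qquad \mathrm E\,w_i(a)^2=\frac2{k(k+1)}. \tag{2.6}$$

We measure position along $X$ by the almost surely strictly increasing function
$$h(i)=\sum_{t=1}^i w_t(X_t).$$

**Lemma 4.**

(a) *For all $i$ and $a$, $\ h(\nu(i,a))-h(i)=w_i(a)/p_a$.*

(b) *$\mathrm E\,|h(M)-H_M|\le C$.*

(c) *$(kh(M)-M)/\sqrt M$ converges in law to a centered normal variable of variance $\frac{2S}{k(k+1)}-1$. Also $\operatorname{Prob}(|kh(M)-M|>C+t)\le2e^{-ct^2/M}$ for $t\ge 0$.*

*Proof.* (a) By (2.4) and (2.6),
$$w_{t-1}(a)=w_t(a)\mathbf 1\{X_t\ne a\}+p_a\,w_t(X_t).$$
Iterate this from $t=i+1$ to $t=\nu(i,a)$.

(b) Embed a fresh random word greedily in the reversed word $X_M\cdots X_1$. Given $X$, at least $r$ letters are embedded with probability equal to the total weight of the distinct subsequences of length $r$. So the expected number of embedded letters is $H_M$.

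The letter being sought is a Markov chain with initial law $p$, and its transition matrix on reading $b$ is $P_b$. Hence
$$H_M=\sum_{i=1}^M\big(pP_{X_M}\cdots P_{X_{i+1}}\big)(X_i).$$
Compare this with $h(M)$ term by term, using (2.5).

(c) Let $f(w)=\sum_a w(a)/p_a$. By (2.4),
$$kw_i(X_i)-1=f(w_{i-1})-f(w_i)+d_i,\qquad d_i=\frac{w_i(X_i)}{p_{X_i}}-1 .$$
The $d_i$ are bounded, stationary and ergodic, and $\mathrm E(d_i\mid X_{i+1},X_{i+2},\dots)=0$. By (2.6), $\mathrm E\,d_i^2=2S/(k(k+1))-1$. Apply the martingale central limit theorem and Azuma's inequality to $d_M,\dots,d_1$. ∎

### 2.3 Martingales

Let $\mathcal F_j$ be generated by all of $X$ and by $Y_1,\dots,Y_j$. Put $v_{0,j}=p$, and $v_{m,j}=w_{T_m(j)}$ for $m\ge1$. For $m\ge0$ define
$$\zeta_m(j+1)=\frac{1-k\,v_{m,j}(Y_{j+1})}{p_{Y_{j+1}}},\qquad W_m(j)=\sum_{t=1}^j\zeta_m(t).$$
Each $v_{m,j}$ is an $\mathcal F_j$-measurable probability vector. So the $W_m$ are martingales with bounded increments, and
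$$\mathrm E\big(\zeta_l(j+1)\zeta_m(j+1)\mid\mathcal F_j\big)=Q(v_{l,j},v_{m,j}),\qquad Q(v,v')=\sum_a\frac{(1-kv(a))(1-kv'(a))}{p_a}.$$
For uniform $w$ and fixed $v$, (2.6) gives
$$\mathrm E\,Q(w,w)=\sigma^2,\qquad \mathrm E\,Q(w,v)=0,\qquad Q(p,p)=S-k^2. \tag{2.7}$$

Now change coordinates. For $m\ge1$ let
$$U_m(j)=\sum_{t=1}^j\frac1{p_{Y_t}}-k\,h(T_m(j)),$$
and let
$$\widehat R=\sum_{t=1}^N\frac1{p_{Y_t}}-k\,h(M)=kN-M+W_0(N)-(kh(M)-M). \tag{2.8}$$
Then (2.1) becomes
$$L(M,N)\le N-m\iff U_m(N)<\widehat R. \tag{2.9}$$
By Lemma 4(a), the recursion (2.2) becomes $U_1=W_1$ and, for $m\ge2$,
$$U_m(j+1)=\max\big\{U_m(j)+\zeta_m(j+1),\ U_{m-1}(j)+1/p_{Y_{j+1}}\big\}. \tag{2.10}$$
Thus $A_m=U_m-W_m$ is nondecreasing and starts at $0$.

The increments of $U_m$ are bounded, by (2.3) and Lemma 4(a). Unfolding (2.10) therefore gives
$$U_m(j)=\max_{0\le t\le j}\big[U_{m-1}(t)+W_m(j)-W_m(t)\big]+O(1).$$
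By induction,
$$\Big|U_m(j)-\max_{0=t_0\le t_1\le\dots\le t_m=j}\ \sum_{l=1}^m\big(W_l(t_l)-W_l(t_{l-1})\big)\Big|\le Cm, \tag{2.11}$$
where the $t_l$ are integers.

## 3 Brownian Approximation

Let $N$ be large, and put
$$n=\lfloor N^{1/24}\rfloor,\qquad \Lambda=\lceil(\log N)^3\rceil .$$
An event holds *with overwhelming probability* (w.o.p.) if its complement has probability at most $Ce^{-c\Lambda}$. An intersection of polynomially many such events, with uniform constants, again holds w.o.p.

For independent standard Brownian motions $B_1,B_2,\dots$ let
$$D_m(t)=\max_{0=t_0\le\dots\le t_m=t}\ \sum_{l=1}^m\big(B_l(t_l)-B_l(t_{l-1})\big).$$

**Proposition 5.** *The words can be coupled with independent standard Brownian motions $B_0,\dots,B_n$, jointly independent of $X$, so that w.o.p.*
$$\big|W_0(N)-\sqrt{S-k^2}\,B_0(N)\big|+\max_{1\le m\le n,\ j\le N}\big|U_m(j)-\sigma D_m(j)\big|\le N^{1/2-1/130}.$$

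We first show that the particles are rarely close together, then that their martingales are nearly orthogonal, and finally construct the coupling.

Put $\tilde w_i=\mathrm E(w_i\mid X_{i+1},\dots,X_{i+\Lambda})$. This point lies in the convex set of (2.5) with $r=\Lambda$. So w.o.p.
$$|w_i-\tilde w_i|\le N^{-2}\quad\text{and}\quad \nu(i,a)\le i+\Lambda\qquad\text{for all }i\le N^2\text{ and all }a. \tag{3.1}$$
On this event no particle passes $\Lambda N$ by time $N$.

For fixed $t_1,\dots,t_m$, the sum in (2.11) consists of at most $N$ bounded martingale differences. There are at most $(N+1)^n$ choices of these times. By Azuma's inequality, w.o.p.
$$|W_m(j)|,\ |U_m(j)|,\ A_m(j)\le C\sqrt{nN\Lambda}\qquad(1\le m\le n,\ j\le N). \tag{3.2}$$

### 3.1 Collisions

The first lemma says that neighboring particles cannot receive nearly equal increments for long. Let $\eta=\Lambda^{-5}$.

**Lemma 6.** *W.o.p., for all $2\le m\le n$ and $n\le j\le N-2\Lambda^2$, there is $t\in[j,j+2\Lambda^2)$ with $|v_{m,t}-v_{m-1,t}|\ge\eta$.*

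*Proof.* We first claim that for $i<i'$ and $v\in\mathcal S$,
$$\operatorname{Prob}(|w_i-w_{i'}|\le3\eta)\le C\eta,\qquad \operatorname{Prob}(|w_{i'}-v|\le3\eta)\le C\eta. \tag{3.3}$$
The second bound holds because $w_{i'}$ is uniform.

For the first, condition on $X_{i+1},\dots,X_{i'}$ and put $b=X_{i+1}$. Then $w_{i'}$ is still uniform, and $w_i=w_{i'}P$ for a fixed product $P$ whose last factor is $P_b$. By (2.4), $(wP)(b)\le p_b$ for all $w\in\mathcal S$. So the linear function $w\mapsto w(b)-(wP)(b)$ is at least $1-p_b$ at $e_b$. The part of $\mathcal S$ where its absolute value is at most $3\eta$ is therefore empty or contained in a slab of width $C\eta$. This proves (3.3).

Suppose that (3.1) holds and the conclusion fails for some $m$ and $j$. For $0\le s<\Lambda$ put
$$i_s=T_m(j+2\Lambda s),\qquad i'_s=T_{m-1}(j+2\Lambda s).$$
Then $i_s<i_s'\le N^2$, both sequences have increments in $[2\Lambda,2\Lambda^2]$, and all the events
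$$E_s=\{|\tilde w_{i_s}-\tilde w_{i'_s}|\le2\eta\}$$
occur. There are at most $CN^4(2\Lambda^2)^{2\Lambda}$ possible pairs of sequences. Fix one.

The events $E_0,\dots,E_{s-1}$ are determined by the letters up to position $i'_s-\Lambda$. If $i_s\ge i_s'-\Lambda$, then $E_s$ is independent of these letters, and we use the first bound in (3.3). Otherwise $\tilde w_{i_s}$ is determined by the letters up to $i'_s$; we condition on them and use the second bound. In both cases, replacing $\tilde w$ by $w$ costs a probability $o(\eta)$, by (2.5).

So $E_s$ has conditional probability at most $C\eta$ given the earlier events. The union bound is $CN^4(C\Lambda^4\eta)^\Lambda\le Ce^{-\Lambda}$. ∎

For $m\ge2$, call a time $j$ *crowded for $m$* if $T_{m-1}(j)-T_m(j)\le\Lambda$. No time is crowded for $m=0$ or $m=1$.

**Lemma 7.** *W.o.p., for each $m\le n$, at most $K=\Lambda^{15}\sqrt{nN}$ times $j<N$ are crowded for $m$.*

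*Proof.* Let $m\ge 2$. The gap
$$G(j)=U_m(j)-U_{m-1}(j)=k\big[h(T_{m-1}(j))-h(T_m(j))\big]$$
is nonnegative, starts at $0$, and has bounded increments. At a crowded time it is at most $k\Lambda$. It is then at most $r=C\Lambda^2$ during the next $2\Lambda^2$ steps.

Put $y_{t+1}=\zeta_m(t+1)-\zeta_{m-1}(t+1)$ and
$$V=\sum_{t<N}\mathbf 1\{G(t)\le r\}\,\mathrm E(y_{t+1}^2\mid\mathcal F_t).$$
By the Cauchy–Schwarz inequality, $\mathrm E(y_{t+1}^2\mid\mathcal F_t)\ge|v_{m,t}-v_{m-1,t}|^2$. By Lemma 6, the number of crowded times is w.o.p. at most
$$n+2\Lambda^2+2\Lambda^2\eta^{-2}V. \tag{3.4}$$

We bound $V$ by a discrete version of Tanaka's formula. Let $g$ be the convex $C^1$ function that equals $x^2/2$ on $[-2r,2r]$ and is linear on each side of this interval. Since $|g'|\le2r$ and $G=W_m-W_{m-1}+A_m-A_{m-1}$,
$$\sum_{t<N}\big[g(G(t)+y_{t+1})-g(G(t))\big]\le g(G(N))+2r\big(A_m(N)+A_{m-1}(N)\big).$$
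Each summand on the left is $O(r)$. Its conditional mean is nonnegative by convexity, and equals $\frac12\mathrm E(y_{t+1}^2\mid\mathcal F_t)$ when $G(t)\le r$. Azuma's inequality and (3.2) give $V\le Cr\sqrt{nN\Lambda}$ w.o.p. Substitute this in (3.4). ∎

### 3.2 Covariances

Let $\Sigma=\operatorname{diag}(S-k^2,\sigma^2,\dots,\sigma^2)$, with rows and columns indexed by $0,\dots,n$.

**Lemma 8.** *W.o.p., for all $0\le l,m\le n$ and $j\le N$,*
$$\Big|\sum_{t<j}Q(v_{l,t},v_{m,t})-j\,\Sigma_{lm}\Big|\le\Lambda^{10}n^{1/4}N^{3/4}.$$

*Proof.* We first treat free motion from deterministic starting points. Fix $j_0\le N$ and $i\le i'\le N^2$. Define $\phi_0=i$ and $\phi_{t+1}=\nu(\phi_t,Y_{j_0+t+1})$, and define $\phi'_t$ in the same way from $i'$. Then $\phi_t\le\phi'_t$. Let $(x_t)$ be any of the three sequences
$$Q(\tilde w_{\phi'_t},\tilde w_{\phi'_t})-\mathrm E\,Q(\tilde w_0,\tilde w_0),\qquad Q(\tilde w_{\phi'_t},p),\qquad Q(\tilde w_{\phi'_t},\tilde w_{\phi_t})\,\mathbf 1\{\phi'_t-\phi_t>\Lambda\}.$$

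Given $Y$, each $\phi'_t$ is a stopping time for the letters of $X$. Let $\mathcal G_t$ be generated by $Y$ and the word $X_1\cdots X_{\phi'_t}$. Then $\tilde w_{\phi'_t}$ is independent of $\mathcal G_t$ and has the law of $\tilde w_0$, whose coordinates have mean $1/k$. The indicator is $\mathcal G_t$-measurable, and so is $\tilde w_{\phi_t}$ when the indicator is $1$. Hence $\mathrm E(x_t\mid\mathcal G_t)=0$.

Moreover $x_t$ is bounded, and it is $\mathcal G_{t+\Lambda}$-measurable because $\phi'_{t+\Lambda}\ge\phi'_t+\Lambda$. Apply Azuma's inequality in each residue class of $t$ modulo $\Lambda$. We find that w.o.p.
$$\Big|\sum_{t<u}x_t\Big|\le\Lambda\sqrt{u+\Lambda}\le\Lambda^2\sqrt u, \tag{3.5}$$
simultaneously for all $j_0,i,i'$ and all $1\le u\le N$. Because the bound is simultaneous, it applies to random starting data as well.

Now take $l\le m$ with $m\ge1$; for $l=m=0$ the error is zero. Remove from $[0,j)$ the times that are crowded for $l$ or for $m$. By Lemma 7, at most $2K$ times are removed, and at most $2K+1$ intervals remain.

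By (3.1), the particles concerned move freely on each remaining interval. If $1\le l<m$, then on these intervals we also have $T_l-T_m\ge T_{m-1}-T_m>\Lambda$. So (3.5) applies on each interval, with the first sequence if $l=m$, the second if $l=0$, and the third otherwise.

Replacing $\tilde w$ by $w$, and $\mathrm E\,Q(\tilde w_0,\tilde w_0)$ by $\sigma^2$, costs $O(1)$ in total. By the Cauchy–Schwarz inequality the whole error is at most $CK+\Lambda^2\sqrt{(2K+1)N}$, which is within the stated bound. ∎

### 3.3 Proof of Proposition 5

We embed $W=(W_0,\dots,W_n)$ in a continuous martingale and then add a small noise that makes its quadratic variation deterministic. Both devices are familiar from the study of central limit theorems; see [4, 8].

Generate $Y_j$ as a function of the increment over $[j-1,j]$ of a Brownian motion $\beta$ independent of $X$. Define
$$W(t)=\mathrm E\big(W(\lceil t\rceil)\mid X,\ \beta|_{[0,t]}\big).$$
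This is a continuous martingale. Write $[W](t)$ for its matrix of quadratic covariations.

On $[j,j+1]$ each coordinate stays within $C$ of its initial value. By time change, its quadratic variation there is at most a Brownian exit time from a bounded interval. So the entries of $[W](j+1)-[W](j)$ have uniformly exponential conditional tails. Their conditional means are $Q(v_{l,j},v_{m,j})$.

By Bernstein's inequality for martingales, w.o.p. each entry of $[W](j)$ is within $N^{2/3}$ of the corresponding sum in Lemma 8. Hence, in operator norm, w.o.p.
$$\max_{j\le N}\big\|[W](j)-j\Sigma\big\|\le\varepsilon:=\Lambda^{11}n^{5/4}N^{3/4}. \tag{3.6}$$

Let $\ell=\lfloor\sqrt{N\varepsilon}\rfloor$, and consider the blocks $[(b-1)\ell,b\ell]$ contained in $[0,N]$. In block $b$, stop the increment of $W$ if the largest eigenvalue of
$$[W](t)-[W]((b-1)\ell)-\ell\Sigma$$
reaches $3\varepsilon$. Call the resulting increment $I_b$, and its quadratic covariation matrix $V_b$. Then
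$$V_b\preceq\Sigma':=\ell\Sigma+3\varepsilon\,\mathrm{Id}.$$
The process $[W]$ increases in the positive semidefinite order. So on the event (3.6) no block is stopped, and $\|\Sigma'-V_b\|\le5\varepsilon$.

Take independent standard Gaussian vectors $g_b$, independent of $X$ and $\beta$, and put
$$J_b=I_b+(\Sigma'-V_b)^{1/2}g_b.$$
Condition on $X$, on $\beta$ up to the start of block $b$, and on $g_1,\dots,g_{b-1}$. For every $u\in\mathbb R^{n+1}$, the conditional expectations satisfy
$$\mathrm E\,e^{iu\cdot J_b}=e^{-u\cdot\Sigma'u/2}\ \mathrm E\,e^{iu\cdot I_b+u\cdot V_bu/2}=e^{-u\cdot\Sigma'u/2},$$
because the stopped exponential martingale is bounded. So the $J_b$ are independent centered Gaussian vectors of covariance $\Sigma'$, jointly independent of $X$.

After enlarging the probability space we may therefore write
$$J_b=\mathbf B(b\ell)-\mathbf B((b-1)\ell)+\sqrt{3\varepsilon}\,g'_b,\qquad \mathbf B=\big(\sqrt{S-k^2}\,B_0,\ \sigma B_1,\dots,\sigma B_n\big).$$
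Here the $B_m$ are independent standard Brownian motions, jointly independent of $X$, and the $g'_b$ are independent standard Gaussian vectors.

On (3.6), the value of $W-\mathbf B$ at a block endpoint is a partial sum of the $\sqrt{3\varepsilon}\,g_b'$ minus a partial sum of the $(\Sigma'-V_b)^{1/2}g_b$. The coordinates of the first sum are Gaussian with variance at most $3\varepsilon N/\ell$. Given $X$ and $\beta$, those of the second are Gaussian with variance at most $5\varepsilon N/\ell$. Over any time interval of length at most $\ell$, the coordinates of $W$ and $\mathbf B$ move by at most $\sqrt{\ell\Lambda}$ w.o.p. Thus w.o.p.
$$\max_{m\le n}\ \sup_{t\le N}|W_m(\lfloor t\rfloor)-\mathbf B_m(t)|\le C\sqrt\Lambda\,(N\varepsilon)^{1/4}\le\Lambda^4n^{5/16}N^{7/16}.$$
By (2.11), the error in the proposition is at most
$$C\Lambda^4n^{21/16}N^{7/16}\le C\Lambda^4N^{1/2-1/128},$$
which is below $N^{1/2-1/130}$ for large $N$. ∎

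## 4 Limiting Distribution

We use two facts from random matrix theory. Baryshnikov [2] and Gravner, Tracy and Widom [11] proved that
$$D_m(N)\ \text{has the law of}\ \sqrt N\,\lambda_m. \tag{4.1}$$
By [24], as $m\to\infty$,
$$\operatorname{Prob}\big(\lambda_m\le2\sqrt m+xm^{-1/6}\big)\to F_2(x). \tag{4.2}$$

Work in the coupling of Proposition 5, with $M/N\to k$, and put
$$R^*=kN-M+\sqrt{S-k^2}\,B_0(N)-(kh(M)-M).$$
This variable is independent of $B_1,\dots,B_n$. By (2.8) and Lemma 4(b), with probability tending to one,
$$|\widehat R-R^*|+|R-R^*|\le3N^{1/2-1/130}. \tag{4.3}$$
Since $B_0$ is independent of $X$, Lemma 4(c) shows that $(R^*-kN+M)/\sqrt N$ converges in law to a centered normal variable of variance
$$S-k^2+k\Big(\frac{2S}{k(k+1)}-1\Big)=\tau^2. \tag{4.4}$$

### 4.1 The critical window

*Proof of Theorem 1.* By Proposition 5, (4.1), (4.3) and (4.4), the pair $(U_m(N),\widehat R)/\sqrt N$ converges in law to $(\sigma\lambda_m,\ s-\tau Z)$. The limit in the theorem now follows from (2.9).

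To obtain (1.1), note that the density of the unordered GUE eigenvalues is $\Delta(\xi)^2/(1!\cdots m!)$ times the standard Gaussian density on $\mathbb R^m$. Adding $\sqrt\theta\,Z$ to every eigenvalue leaves $\Delta$ unchanged. It replaces the Gaussian covariance by $\mathrm{Id}+\theta\mathbf 1\mathbf 1^{\mathsf T}$, whose determinant is $1+m\theta$ and whose inverse is $\mathrm{Id}-\frac{\theta}{1+m\theta}\mathbf 1\mathbf 1^{\mathsf T}$. ∎

### 4.2 The Tracy–Widom regime

*Proof of Theorem 2.* Put
$$\mu_0=\frac{(kN-M)^2}{4\sigma^2N},\qquad \mu^*=\frac{(R^*)^2}{4\sigma^2N}.$$
By hypothesis $\mu_0\to\infty$ and $\mu_0\le CN^{1/25}$. Therefore
$$N^{-1/130}=o(\mu_0^{-1/6}). \tag{4.5}$$
Below, $o(\cdot)$ is meant in probability. By (4.4), $R^*=(1+o(1))(kN-M)$, so $\mu^*=(1+o(1))\mu_0$. By (4.3) and (4.5), $\mu-\mu^*=o(\mu_0^{1/3})$. It therefore suffices to prove the theorem with $\mu^*$ in place of $\mu$.

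Fix $x$ and let $m=\lceil\mu^*-x(\mu^*)^{1/3}\rceil$. The event in question is then $\{L(M,N)\le N-m\}$. The integer $m$ is a function of $X$ and $B_0$. It tends to infinity in probability, and it is at most $n$ with probability tending to one. With probability tending to one we also have $R^*>0$, and then
$$\frac{R^*}{\sigma\sqrt N}=2\sqrt{\mu^*}=2\sqrt m+(x+o(1))\,m^{-1/6}.$$
By (2.9), Proposition 5, (4.3) and (4.5), outside an event of vanishing probability our event is
$$\frac{D_m(N)}{\sqrt N}<2\sqrt m+(x+o(1))\,m^{-1/6}.$$
Given $X$ and $B_0$, the left side has the law of $\lambda_m$. By (4.2) and the continuity of $F_2$, the conditional probability tends to $F_2(x)$ in probability. Averaging gives both assertions. ∎

The random centering is needed. By (4.3) and (4.4), $(\mu-\mu_0)/\sqrt{\mu_0}$ tends in law to $\sqrt\theta\,Z$. So under the hypotheses of Theorem 2,
$$\frac{L(M,N)-N+\mu_0}{\sqrt{\mu_0}}\ \Longrightarrow\ \sqrt\theta\,Z .$$
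Thus $L$ has a Gaussian component of order $\mu_0^{1/2}$, contributed by the two words separately, and a Tracy–Widom component of order $\mu_0^{1/3}$.

### 4.3 The mean

*Proof of Theorem 3.* By the bounded differences inequality, $L(\lfloor\rho N\rfloor,N)/N\to\gamma(\rho)$ in probability. We cut a long word into $B$ blocks of length $N$, and let $B\to\infty$ with $N$ large and fixed.

*One block.* The variable $\lambda_m$ is a $1$-Lipschitz function of standard Gaussian variables, and by (4.2) its median is $2\sqrt m+O(1)$. So $|\lambda_m-2\sqrt m|\le\Lambda$ w.o.p. We also have
$$kN-T_m(N)=U_m(N)-W_0(N)+\big[kh(T_m(N))-T_m(N)\big].$$
Use Proposition 5, (4.1), and Lemma 4(c) at all positions up to $\Lambda N$. It follows that w.o.p.
$$\big|kN-T_m(N)-2\sigma\sqrt{mN}\big|\le C\Lambda\sqrt N\qquad(1\le m\le n). \tag{4.6}$$

*Many blocks.* Fix $m_1,\dots,m_B\in\{1,\dots,N+1\}$. Embed the successive blocks of $Y_1\cdots Y_{BN}$ in $X$, each as early as possible, allowing $m_b-1$ deletions in block $b$. Let $T^{(b)}$ be the number of letters of $X$ consumed by block $b$. Given $Y$, the successive endpoints are stopping times. So the $T^{(b)}$ are independent, and $T^{(b)}$ has the law of $T_{m_b}(N)$. Finishing a block earlier never delays later blocks, so
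$$T_m(BN)=\min\Big\{\sum_bT^{(b)}:\ \sum_b(m_b-1)\le m-1\Big\}. \tag{4.7}$$
Fix $\kappa\in(0,1)$.

*Upper bound for $1-\gamma$.* Take every $m_b$ equal to $m=\lceil N^{1/25}\rceil$. Since $0\le T_m(N)\le T_1(N)$ and $\mathrm E\,T_1(N)^2\le CN^2$, (4.6) gives
$$\mathrm E\,T_m(N)/N=k-(2\sigma+o(1))N^{-12/25}.$$
As $\delta\downarrow0$, choose $N$ so that $2\sigma N^{-12/25}\sim(1+\kappa)\delta$. Then $\mathrm E\,T_m(N)<(k-\delta)N$ for small $\delta$. By (4.7) and the law of large numbers,
$$1-\gamma(k-\delta)\le\frac{m-1}N\le\big((1+\kappa)^2+o(1)\big)\frac{\delta^2}{4\sigma^2}. \tag{4.8}$$

*Lower bound for $1-\gamma$.* Charge a price $\omega=\sigma N^{12/25}$ for each deletion, and put
$$z=\frac{\sigma^2N}{\omega}=\sigma N^{13/25},\qquad \Xi_m=kN-T_m(N)-\omega(m-1)\quad(1\le m\le N+1).$$
For a fixed set of $m-1$ deleted positions, the embedding length is a sum of $N-m+1$ independent, identically distributed, nonnegative variables with mean $k$ and finite variance. Such a sum has a sub-Gaussian lower tail. A union bound over the deleted positions gives, for $t\ge0$,
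$$\operatorname{Prob}(\Xi_m>t)\le N^{m-1}\exp\big(-c\,(t+\omega(m-1)/2)^2/N\big). \tag{4.9}$$

If $m>n$, then (4.9) shows that $\Xi_m\le0$ w.o.p. If $m\le n$, then (4.6) and the inequality $2\sigma\sqrt{mN}\le\omega m+z$ show that $\Xi_m\le(1+o(1))z$ w.o.p. Also, for every $m$ and every $t\ge Cz\log N$, the cross term in the square in (4.9) absorbs the factor $N^{m-1}$, and the bound becomes $e^{-ct^2/N}$.

With $\alpha=(\log N)^{3/2}/z$ we obtain, uniformly in $m$,
$$\mathrm E\,e^{\alpha\Xi_m}\le e^{(1+o(1))\alpha z}+Ce^{-c\Lambda+C(\log N)^{5/2}}+\int_{Cz\log N}^\infty\alpha e^{\alpha t-ct^2/N}\,dt=e^{(1+o(1))\alpha z}.$$
There are $(N+1)^B$ choices of $(m_b)$. By independence and Markov's inequality, the probability that some choice has
$$\sum_b\big(kN-T^{(b)}-\omega(m_b-1)\big)>(1+\kappa)Bz$$
is at most
$$\Big[(N+1)\,e^{-(\kappa-o(1))(\log N)^{3/2}}\Big]^B.$$
For large fixed $N$ this tends to zero as $B\to\infty$. By (4.7), with probability tending to one,
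$$kBN-T_m(BN)\le\omega(m-1)+(1+\kappa)Bz\qquad\text{for all }m\ge1 .$$

Let $M=\lfloor(k-\delta)BN\rfloor$ and take $m-1=BN-L(M,BN)$, so that $T_m(BN)\le M$. Dividing by $BN$ and letting $B\to\infty$ gives
$$\delta\le\omega\big(1-\gamma(k-\delta)\big)+(1+\kappa)\sigma^2/\omega .$$
As $\delta\downarrow0$, choose $N$ so that $\omega\sim2\sigma^2/\delta$. Then
$$1-\gamma(k-\delta)\ge(1-\kappa-o(1))\frac{\delta^2}{4\sigma^2}.$$
Since $\kappa$ is arbitrary, this and (4.8) prove the theorem. ∎
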